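\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\tv}{\tilde v}

\begin{document}

\title{Global regularity below the ground state for focusing KdV equations with weak dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing equation $u_t-|D|^\alpha u_x+(u^p)_x=0$ on the line, with $p\ge3$ and with dispersion $\alpha<1$ weaker than that of the Benjamin-Ono equation. We prove that (i) the lifespan of a classical solution is bounded below in terms of its energy norm, so that no shocks can form, and (ii) classical solutions below the ground state are global. For $p\ge5$ this covers the whole energy subcritical range $\alpha>\frac{p-1}{p+1}$. The cubic equation is covered for $\alpha>\frac23$, and the quartic one for $\alpha>\frac57$.
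\end{abstract}

\maketitle

\section{Introduction}

We consider real valued solutions to the focusing fractional KdV equation
\begin{equation}\label{eq}
u_t-|D|^\alpha u_x+(u^p)_x=0,\qquad u(0)=u_0,\qquad x\in\R,
\end{equation}
where $p\ge3$ is an integer, $0<\alpha<1$ and $D=-i\partial_x$. The values $\alpha=2$ and $\alpha=1$ would give the generalized KdV and Benjamin-Ono equations. For $\alpha<1$ the problem is a model for the competition between a weak dispersion and the steepening caused by a scalar conservation law.

For $\alpha\ge1$ there is an extensive low regularity theory, see for instance \cite{KT,V,MT,BCS}. When this theory reaches the energy space, the conservation laws give global solutions below the ground state, see \cite{FLP}. Some restriction on the size is needed, as shown by the blow-up solution of Martel and Pilod \cite{MP} for $p=3$, $\alpha=1$. Much less is known for $\alpha<1$. Molinet, Pilod and Vento \cite{MPV} proved global well-posedness for the quadratic equation when $\alpha>\frac67$. For the cubic equation, Saut and Wang \cite{SW} obtained global solutions for data which are small and localized. Klein, Saut and Wang \cite{KSW} studied large solutions numerically. They pointed out the lack of a local theory below the hyperbolic threshold $H^{3/2}$, and predicted that solutions may blow up but never form shocks. To our knowledge it has been open, for every $p\ge3$ and $\alpha<1$, whether a smooth solution which is bounded in the energy space must remain smooth.

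The aim of this article is to answer this question. In the range \eqref{range} below we obtain:

(i) a lifespan bound for classical solutions which involves only the energy norm of the data, and as a consequence the absence of shocks;

(ii) global regularity below the ground state, with no localization assumption on the data.

The equation \eqref{eq} conserves the mass and the energy,
\[
M(u)=\int u^2\,dx,\qquad E(u)=\int\frac12\big||D|^{\frac\alpha2}u\big|^2-\frac{u^{p+1}}{p+1}\,dx,
\]
so the energy space is $H^{\alpha/2}$. The scaling exponent is $s_c=\frac12-\frac\alpha{p-1}$. Thus the problem is always mass supercritical, and it is energy subcritical exactly when $\alpha>\frac{p-1}{p+1}$. Throughout we assume that
\begin{equation}\label{range}
\alpha_p<\alpha<1,\qquad \alpha_3=\frac23,\quad\alpha_4=\frac57,\quad\alpha_p=\frac{p-1}{p+1}\ \text{ for }p\ge5.
\end{equation}

We take for granted the classical local theory, which does not use dispersion, see \cite{K,ABFS}. For $s>\frac32$ and $u_0\in H^s$ there is a unique maximal solution $u\in C([0,T^*);H^s)$, and $T^*$ is bounded below in terms of $\|u_0\|_{H^s}$. On compact subintervals $u$ depends continuously on $u_0$. It conserves $M$ and $E$, and it belongs to $C([0,T^*);H^\infty)$ if $u_0\in H^\infty$. Our first result replaces the $H^s$ norm in the lifespan bound by the energy norm.

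\begin{theorem}\label{t:life}
Assume \eqref{range}, and let $s>\frac32$, $R\ge1$. There is $T=T(\alpha,p,s,R)>0$ such that for each $u_0\in H^s$ with $\|u_0\|_{H^{\alpha/2}}\le R$ we have $T^*>T$ and
\begin{equation}\label{Hs}
\sup_{0\le t\le T}\|u(t)\|_{H^s}\le C(\alpha,p,s)\,(1+\|u_0\|_{H^s}).
\end{equation}
Moreover, for any $H^s$ solution with $T^*<\infty$, both $\|u(t)\|_{H^{\alpha/2}}$ and $\|u(t)\|_{L^\infty}$ tend to infinity as $t\to T^*$.
\end{theorem}

The last assertion excludes shocks, that is, blow-up of the slope at bounded amplitude.

In the energy subcritical range the equation $|D|^\alpha Q+Q=Q^p$ has a unique positive even ground state $Q$, see \cite{W,FL}. It determines the threshold in our second result. We set
\[
k_*=\frac{\alpha(p+1)-(p-1)}{p-1-2\alpha}>0,
\]
so that $M^{k_*}E$ is scale invariant.

\begin{theorem}\label{t:global}
Assume \eqref{range}. Let $u_0\in H^s$, $s>\frac32$, satisfy
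\begin{equation}\label{below}
\begin{aligned}
M(u_0)^{k_*}E(u_0)&<M(Q)^{k_*}E(Q),\\
M(u_0)^{k_*}\||D|^{\frac\alpha2}u_0\|_{L^2}^2&<M(Q)^{k_*}\||D|^{\frac\alpha2}Q\|_{L^2}^2.
\end{aligned}
\end{equation}
Then the solution to \eqref{eq} is global, $u\in C(\R;H^s)$. It is bounded in $H^{\alpha/2}$, and its $H^s$ norm grows at most exponentially.
\end{theorem}

For $p\ge5$ these results cover all the energy subcritical values of $\alpha<1$. For the two lowest powers they do not: the ranges $\frac12<\alpha\le\frac23$ for $p=3$ and $\frac35<\alpha\le\frac57$ for $p=4$ are left open. We make no claim about uniqueness for data which are only in the energy space.

Since $\alpha/2<1/2$, the energy does not control even the amplitude of $u$. Instead of trying to bound $u_x$ pointwise, we estimate the transfer of mass between frequencies by means of bilinear $L^2$ bounds. The framework is due to Ifrim and Tataru \cite{IT1,IT2,IT4}, who developed it for small solutions of cubic equations with phase rotation symmetry. It consists of frequency localized density-flux identities and interaction Morawetz estimates, combined in a bootstrap argument with frequency envelopes. Interaction Morawetz estimates go back to \cite{CKSTT2}, with a one dimensional bilinear version in \cite{PV}; for frequency envelopes see \cite{T}. When $p=3$ we add a quartic correction to the densities and leave the unknown unchanged. Such corrections were used for semilinear problems in \cite{CKSTT1}, and for quasilinear ones in the modified energy method of \cite{HITW,HIT}.

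In our setting the solution is real and large, and the potential term in the Morawetz identity has the unfavorable sign. Two observations deal with this. The first is that every symbol which describes the transfer of mass between comparable frequencies is symmetric and odd. This alone produces a factor which the Morawetz identity controls. The other factors are bounded using the same identity and a Gagliardo-Nirenberg inequality, so no Strichartz estimates are needed. This suffices for $p\ge4$.

The second concerns $p=3$. Here one expects envelope solitons at every frequency $\lambda$, and hence a failure of the linear bilinear bounds between nearby frequencies. We allow a loss which is largest at equal frequencies and tapers off to zero at a fixed frequency ratio, and show that the corrected densities tolerate it. For comparison with \cite{IT2}, rescaling $\lambda$ to $1$ gives waves of size $\epsilon=\lambda^{\frac12-\alpha}$ which must be followed for a time $\lambda^{1+\alpha}$. The $\epsilon^{-8}$ time scale of \cite{IT2} then corresponds to $\alpha=\frac57$, while $\alpha=\frac23$ corresponds to $\epsilon^{-10}$.

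The paper is organized as follows. In Section~\ref{s:boot} we state the frequency localized bounds and set up the bootstrap. The density-flux identities are proved in Section~\ref{s:df}, first for $p\ge4$ and then for $p=3$. In Section~\ref{s:mor} we use them to close the bootstrap, and in Section~\ref{s:end} we deduce the two theorems. Appendix~\ref{s:div} contains the division lemma for the symbols.

\section{The frequency localized bounds}\label{s:boot}

\subsection{Notations}
We write $\omega(\xi)=\xi|\xi|^\alpha$, so that \eqref{eq} reads $u_t=i\omega(D)u-(u^p)_x$. Let $\gamma=\frac{1-\alpha}2$. By \eqref{range} we can fix $\delta>0$ with
\begin{equation}\label{delta}
10\delta\le3\alpha-2,\qquad10\delta\le\alpha-(p-1)\gamma,\qquad\text{and}\quad10\delta\le7\alpha-5\ \text{ if }p=4.
\end{equation}
We also fix $0<\kappa\le\delta/100$. One more smallness condition on $\kappa$, depending only on $\alpha$, is imposed in Lemma~\ref{l:pos}.

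Frequencies $\lambda,\mu,\nu$ range over $\cD=e^{\kappa\Z}$, and $d(\lambda,\mu)=|\log(\lambda/\mu)|$. Choose $\varphi\in C_c^\infty(-1,1)$ with $\varphi\ge0$ and $\sum_{n\in\Z}\varphi(\cdot-n)=1$. Let $P_\lambda$ be the multiplier with symbol $\varphi(\kappa^{-1}\log(\xi/\lambda))$ for $\xi>0$ and $0$ for $\xi\le0$. We set
\[
v_\lambda=P_\lambda u,\qquad u_\lambda=v_\lambda+\bar v_\lambda,\qquad u=\sum_{\lambda\in\cD}u_\lambda.
\]
Space-time norms are taken over $[0,T]\times\R$ with $T\le1$, and $\|\cdot\|_q$ is the $L^q_{t,x}$ norm.

Translations are denoted by $f^h(x)=f(x+h)$. The bracket $[f_1\cdots f_n]$ stands for any function of the form
\[
\int|f_1^{h_1}|\cdots|f_n^{h_n}|\,d\mathfrak m(h_1,\dots,h_n),
\]
where $\mathfrak m$ is a positive measure of mass $O(1)$, independent of $t$ and $x$. By Fourier inversion, a multilinear multiplier with symbol $m(\xi/\lambda)$, where $m\in C_c^\infty(\R^n)$ is fixed, is bounded pointwise by the bracket of its arguments. Sums of frequency pieces inside a bracket are always expanded. For instance, if $f=\sum_{\mu\in S}u_\mu$ then $[fv_\lambda]$ means $\sum_{\mu\in S}[v_\mu v_\lambda]$.

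\subsection{The bootstrap}
Fix $s$ and $R$ as in Theorem~\ref{t:life}. Let $u_0\in H^\infty$ with $\|u_0\|_{H^{\alpha/2}}\le R$. With the unitary Fourier transform, we define the frequency envelope
\[
c_\lambda=\min(1,\lambda^{-s-1})+\big\|\min(1,\langle\xi\rangle/\lambda)^{s+1}\hat u_0\big\|_{L^2}.
\]
It is nonincreasing, and $c_\lambda\approx c_\mu$ when $\lambda\approx\mu$. With $C_0=e^{\kappa(s+1)}$ we have
\begin{equation}\label{env}
\|v_\lambda(0)\|_{L^2}\le C_0c_\lambda,\qquad c_\lambda\le2R\min(1,\lambda^{-\frac\alpha2}),\qquad\sum_{\lambda\ge1}\lambda^{2s}c_\lambda^2\le C_{s,\kappa}(1+\|u_0\|_{H^s}^2).
\end{equation}
For $\mu\le\lambda$ we introduce the bilinear norms and the loss exponents
\[
B(\lambda,\mu)=\sup_{h\in\R}\|\partial_x(v_\lambda\bar v_\mu^h)\|_2,\qquad\theta(\lambda,\mu)=\theta_0\,(1-4d(\lambda,\mu))_+,
\]
where $\theta_0=\alpha$ if $p=3$ and $\theta_0=0$ if $p\ge4$. In particular $\theta(\lambda,\mu)=0$ when $\mu\le\frac34\lambda$.

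\begin{proposition}\label{p:main}
There are $K=K(\alpha,p,s)$ and $N=N(\alpha,p,s,R)\ge1$ with the following property. If $u\in C([0,T];H^\infty)$ solves \eqref{eq} and $T\le N^{-s-4}$, then
\begin{align}
\|v_\lambda\|_{L^\infty L^2}&\le2C_0c_\lambda,&&\lambda\in\cD,\label{main-e}\\
B(\lambda,\mu)&\le K\lambda^{1-\frac\alpha2+\frac12\theta(\lambda,\mu)}c_\lambda c_\mu,&&\lambda\ge1,\ \mu\le\lambda.\label{main-b}
\end{align}
\end{proposition}

Since $u$ is smooth and $c_\lambda\ge\min(1,\lambda^{-s-1})$, the best constants in \eqref{main-e} and \eqref{main-b} are finite and continuous in $T$. At $T=0$ they are at most $C_0$, respectively $0$. Hence in the proof we may assume that
\begin{equation}\label{boot}
\text{\eqref{main-e} and \eqref{main-b} hold with their right hand sides doubled.}
\end{equation}
This assumption is in force until the end of Section~\ref{s:mor}. Implicit constants may depend on $\alpha,p,s,K,R$, but never on $N$, $T$ or the frequencies. The constant $N$ is chosen last, and is taken as large as needed.

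\subsection{Consequences of the bootstrap assumption}
By Bernstein's inequality,
\begin{equation}\label{inf}
\|v_\mu\|_\infty\lesssim\mu^{\frac12}c_\mu\lesssim\min(\mu^{\frac12},\mu^\gamma),\qquad\sum_{\mu\le\lambda}\|v_\mu\|_\infty\lesssim\lambda^\gamma.
\end{equation}

\begin{lemma}\label{l:basic}
Let $\lambda\ge1$.

a) If $\mu\le\lambda$ and $d(\lambda,\mu)\ge3\kappa$, then
\begin{equation}\label{bi}
\|[v_\lambda v_\mu]\|_2\lesssim\lambda^{-\frac\alpha2+\frac12\theta(\lambda,\mu)}c_\lambda c_\mu.
\end{equation}
In addition,
\begin{equation}\label{bi-sum}
\sum_{\mu\le\frac34\lambda}\|[v_\lambda v_\mu]\|_2\lesssim\lambda^{-\frac\alpha2}c_\lambda\log(2\lambda),\qquad\sum_{\mu\le\frac34\lambda}\|[v_\lambda\,\partial_xv_\mu]\|_2\lesssim\lambda^{1-\alpha}c_\lambda.
\end{equation}

b) We have
\begin{equation}\label{lin}
\|v_\lambda\|_{L^6L^\infty}^6\lesssim\lambda^{2-\alpha+\theta_0}c_\lambda^6,\qquad\|v_\lambda\|_8^8\lesssim\lambda^{2-\alpha+\theta_0}c_\lambda^8,\qquad\|v_\lambda\|_6^6\lesssim\lambda^{\frac23(2-\alpha+\theta_0)}c_\lambda^6.
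\end{equation}
\end{lemma}

\begin{proof}
a) The product $v_\lambda\bar v_\mu^h$ has frequencies at least $(e^{-\kappa}-e^{-2\kappa})\lambda$, so \eqref{bi} follows from \eqref{boot}. To get \eqref{bi-sum} we sum \eqref{bi} using \eqref{env}. The only exception is the range $\mu\le\lambda^{-\alpha}$ in the first sum, where we use \eqref{inf} instead.

b) For $\rho=|v_\lambda|^2$ we have $\|\rho\|_{L^\infty}^{3/2}\le\frac32\int\rho^{1/2}|\rho_x|\,dx$. Hence $\|\rho\|_{L^\infty}^3\lesssim\|\rho\|_{L^1}\|\rho_x\|_{L^2}^2$. Integrating in time and using the bound for $B(\lambda,\lambda)$ gives the first estimate. The other two follow from it and the $L^\infty L^2$ bound by H\"older's inequality, since $T\le1$.
\end{proof}

For the higher powers we combine these bounds as follows.

\begin{lemma}\label{l:multi}
Let $p\ge4$ and $\lambda\ge1$. Let $\nu,\nu_1,\dots,\nu_4\approx\lambda$ be frequencies which are at least $2$. Then
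\begin{align}
\sum_{\mu_k\lesssim\lambda}\|[v_\nu v_{\mu_1}\cdots v_{\mu_{p-2}}]\|_2&\lesssim\lambda^{\alpha-1-2\delta}c_\lambda,\label{multi2}\\
\sum_{\mu_k\lesssim\lambda}\|[v_{\nu_1}\cdots v_{\nu_4}v_{\mu_1}\cdots v_{\mu_{p-1}}]\|_1&\lesssim\lambda^{-2\delta}c_\lambda^4.\label{multi1}
\end{align}
\end{lemma}

\begin{proof}
The product in \eqref{multi2} is the geometric mean of the $p-2$ functions $|v_\nu||v_{\mu_k}|^{p-2}$, with the factors translated. Likewise, the product in \eqref{multi1} is the geometric mean of the $4(p-1)$ functions $|v_{\nu_i}|^4|v_{\mu_k}|^{p-1}$. By H\"older's inequality it suffices to show, for $\mu\lesssim\nu$ and uniformly in $h$, that
\begin{align}
\big\||v_\nu||v_\mu^h|^{p-2}\big\|_2&\lesssim\nu^{\alpha-1-3\delta}c_\nu\min(1,\mu)^{\frac13},\label{two2}\\
\big\||v_\nu|^4|v_\mu^h|^{p-1}\big\|_1&\lesssim\nu^{-3\delta}c_\nu^4\min(1,\mu)^{\frac13}.\label{two1}
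\end{align}
The summation over the $\mu_k$ then costs only a power of $\log(2\lambda)$.

{\bf Case 1: $\mu>\frac34\nu$.} Then $\mu\approx\nu$. By \eqref{lin}, \eqref{inf} and \eqref{env},
\[
\|v_\nu\|_{2p-2}^{p-1}\lesssim
\begin{cases}
\|v_\nu\|_8^4\|v_\nu\|_\infty^{p-5}\lesssim\nu^{\alpha-1}\nu^{(p-1)\gamma-\alpha}c_\nu,&p\ge5,\\
\nu^{\frac{2-\alpha}3}c_\nu^3\lesssim\nu^{\alpha-1}\nu^{\frac{5-7\alpha}3}c_\nu,&p=4.
\end{cases}
\]
The same holds for $v_\mu$, and \eqref{two2} follows from \eqref{delta}. Multiplying the bound for $v_\mu$ by $\|v_\nu\|_8^4\lesssim\nu^{1-\frac\alpha2}c_\nu^4$ and using $c_\nu\lesssim\nu^{-\alpha/2}$ gives \eqref{two1}.

{\bf Case 2: $\mu\le\frac34\nu$.} By \eqref{bi} the left hand side of \eqref{two2} is $O(\nu^{-\frac\alpha2}c_\nu c_\mu\|v_\mu\|_\infty^{p-3})$. For $1\le\mu\le\nu$ this is bounded by a power of $\mu$, so it is enough to check the two endpoints. They give
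\[
\nu^{\alpha-1}c_\nu\max\big(\nu^{1-\frac32\alpha},\nu^{(p-1)\gamma-\alpha}\big).
\]
For $\mu\le1$ we gain an additional factor $\mu^{1/2}$. This proves \eqref{two2}.

For \eqref{two1} let $g(t)=\int|v_\nu|^2|v_\mu^h|^{p-1}dx$. We have
\[
\|g\|_{L^1}\lesssim\nu^{-\alpha}c_\nu^2c_\mu^2\|v_\mu\|_\infty^{p-3},\qquad\|g\|_{L^\infty}\lesssim c_\nu^2\|v_\mu\|_\infty^{p-1}.
\]
Hence the left hand side of \eqref{two1} is at most
\[
\|v_\nu\|_{L^6L^\infty}^2\|g\|_{L^{3/2}}\lesssim\nu^{\frac23-\alpha}c_\nu^4\cdot c_\mu^{\frac43}\|v_\mu\|_\infty^{p-\frac73}.
\]
The last factor is $O(\mu^{1/3})$ for $\mu\le1$ and $O(\mu^{(p-1)\gamma-\frac23})$ for $\mu\ge1$. The endpoints $\mu=1$ and $\mu=\nu$ give $\nu^{\frac23-\alpha}c_\nu^4$ and $\nu^{(p-1)\gamma-\alpha}c_\nu^4$, and we conclude by \eqref{delta}.
\end{proof}

\section{Density-flux identities}\label{s:df}

In this section $\lambda$ is fixed, and we abbreviate $P=P_\lambda$, $v=v_\lambda$, $c=c_\lambda$. We consider the two densities
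\[
\rho^0=|v|^2,\qquad\rho^1=\Re(\bar v\,Dv).
\]
They have the form $\rho^j=A^j(u,u)$, where for real $f,g$
\[
A^0(f,g)=\Re(\overline{Pf}\,Pg),\qquad A^1(f,g)=\tfrac12\Re\big(\overline{Pf}\,DPg+\overline{Pg}\,DPf\big).
\]
The symbol of $A^j$ is $\lambda^ja^j(\xi/\lambda)$, with $a^j\in C_c^\infty(\R^2)$ independent of $\lambda$. It is real, symmetric, even under $\xi\to-\xi$, and supported where $e^{-\kappa}\le|\xi_1|,|\xi_2|\le e^\kappa$. From the equation we get
\begin{equation}\label{df0}
\partial_t\rho^j=\partial_x\phi^j-2A^j(u,\partial_xu^p).
\end{equation}
Viewed as forms in $\hat v(\xi)\overline{\hat v(\eta)}$, the density $\rho^j$ and the flux $\phi^j$ have the symbols
\begin{equation}\label{symbols}
\Big(\frac{\xi+\eta}2\Big)^j,\qquad\text{respectively}\qquad q(\xi,\eta)\Big(\frac{\xi+\eta}2\Big)^j,\qquad q(\xi,\eta)=\frac{\omega(\xi)-\omega(\eta)}{\xi-\eta}.
\end{equation}
In particular $|\rho^j|\lesssim\lambda^j[v^2]$ and $|\phi^j|\lesssim\lambda^{j+\alpha}[v^2]$.

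With $L=10p$ we define the low frequency part of $u$ and two versions of its middle frequency part,
\[
\ell=\sum_{\nu<\lambda/L}u_\nu,\qquad z=\sum_{\lambda/L\le\nu\le L\lambda}u_\nu,\qquad w=\sum_{\lambda/L^2\le\nu\le L^2\lambda}u_\nu.
\]
We write $[z^n]_*$ for the part of the expanded bracket $[z^n]$ in which at least one factor $v_\nu$ satisfies $d(\nu,\lambda)\le3\kappa$.

\begin{proposition}\label{p:df}
For each $\lambda\in\cD$ and $j=0,1$ there are real functions $\beta^j$, $r^j$, $\sigma^j$ such that
\begin{equation}\label{df}
\partial_t(\rho^j+\beta^j)=\partial_x(\phi^j+r^j)+\sigma^j,
\end{equation}
with the following properties:

(i) Small sources:
\begin{equation}\label{source}
\|\sigma^j\|_1\lesssim N^{-\delta}\lambda^jc_\lambda^2.
\end{equation}

(ii) Pointwise bounds: $|r^j|+\lambda^\alpha|\beta^j|\lesssim\lambda^{j+\alpha}f_\lambda$. Here $f_\lambda=0$ for $\lambda\le N$, while for $\lambda>N$
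\begin{equation}\label{f}
\lambda^\alpha f_\lambda=
\begin{cases}
[z^2(\ell+z)^{p-1}],&p\ge4,\\
[z^4]_*+[\ell^2v^2]+\lambda^{-\alpha}[w^6],&p=3.
\end{cases}
\end{equation}
\end{proposition}

By \eqref{inf} and \eqref{delta}, in all cases we have
\begin{equation}\label{f-small}
f_\lambda\lesssim N^{-\delta}[w^2].
\end{equation}

For $\lambda\le N$ we take $\beta^j=r^j=0$. Since $\frac\alpha2>\frac12-\frac1p$, Bernstein's inequality gives $\|u\|_{L^\infty L^p}\lesssim\sum_\nu\nu^{\frac12-\frac1p}c_\nu\lesssim1$. Therefore
\[
\|A^j(u,\partial_xu^p)\|_1\lesssim T\lambda^{j+\frac32}c\lesssim TN^{s+3}\lambda^jc^2,
\]
which implies \eqref{source}. In the rest of the section $\lambda>N$. We call a term \emph{negligible} if its $L^1_{t,x}$ norm is $O(\lambda^{j-\delta}c^2)$. Real parts are taken at the end, so the intermediate fluxes may be complex.

\subsection{Two reductions}
The first reduction moves a real function $V$ out of the form $A^j$:
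\begin{equation}\label{comm}
\big|A^j(u,\partial_x(Vg))-VA^j(u,\partial_xg)\big|\lesssim\lambda^j[v\,V_x\,g].
\end{equation}
To see this, note that for $i=0,1$ the kernel $k_i$ of $D^iP\partial_x$ satisfies $\int|y||k_i(y)|\,dy\lesssim\lambda^i$. The commutator of this operator with $V$, applied to $g$, is
\[
\int k_i(y)\big(V(x-y)-V(x)\big)g(x-y)\,dy.
\]
This is bounded by $\lambda^i[V_xg]$, and \eqref{comm} follows.

The second reduction uses the symmetry of the symbols. Let $n\ge2$, and let $m$ be a fixed smooth function on $\R^n$ which is real, symmetric and odd. Let $\mathcal M(g)$ be the $n$-linear multiplier with symbol $i\lambda\,m(\xi/\lambda)$, with all its arguments equal to $g$, where $g=z$ or $g=w$.

\begin{lemma}\label{l:red}
We have $\mathcal M(g)=\partial_xF+G$, where $|F|\lesssim[g^n]$ and, for any function $V$,
\begin{equation}\label{G}
\|VG\|_1\lesssim\lambda^{1-\frac\alpha2+\frac{\theta_0}2}c^2\,\big\|V[g^{n-2}]\big\|_2.
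\end{equation}
If $n=2$ then $G=0$. If $m$ is supported in the set
\[
\Sigma=\{\xi:\ e^{-\kappa}\le|\xi_k|\le e^\kappa\text{ for some }k\},
\]
then $|F|\lesssim[g^n]_*$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:div}(a), with $\zeta=\xi_1+\dots+\xi_n$,
\[
m=\zeta m_0+\sum_{k<l}(\xi_k+\xi_l)m_{kl}
\]
away from the coordinate hyperplanes, and $m_{kl}$ vanishes unless $\xi_k\xi_l<0$. The spectrum of $g$ lies in a fixed compact subset of $\R\setminus\{0\}$ dilated by $\lambda$. So we may cut off all these symbols to compact support.

Let $F$ be the multiplier with symbol $m_0(\xi/\lambda)$. We expand the remaining symbols in plane waves. This shows that $G$ is a superposition, with total weight $O(1)$, of products of $\partial_x(v_\nu^h\bar v_{\nu'}^{h'})$, $\nu,\nu'\approx\lambda$, with $n-2$ translates of $g$. Then \eqref{G} follows from \eqref{boot} and the Cauchy-Schwarz inequality.

For the last assertion we multiply the decomposition of $m$ by
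\begin{equation}\label{psi}
\psi(\xi)=1-\prod_k(1-\psi_0(\xi_k)).
\end{equation}
Here $\psi_0$ is smooth and even, equals $1$ for $e^{-\kappa}\le|\xi|\le e^\kappa$, and is supported in $e^{-2\kappa}\le|\xi|\le e^{2\kappa}$. This leaves $m$ unchanged. A multiplier with the factor $\psi(\xi/\lambda)$ vanishes on pieces which all satisfy $d(\nu,\lambda)>3\kappa$.
\end{proof}

For $b\ge1$ the form $A^j(u,\partial_xz^b)=A^j(z,\partial_xz^b)$ equals $\lambda^j\mathcal M(z)$ with $n=b+1$. Its symbol $m$ is the symmetrization of $a^j(\xi_1,\zeta-\xi_1)(\zeta-\xi_1)$, which is real, odd and supported in $\Sigma$.

\subsection{The case \texorpdfstring{$p\ge4$}{p>3}}
Here $\beta^j=0$. We expand $u^p$ in \eqref{df0} and distinguish two types of terms.

{\bf A. Terms with a frequency above $L\lambda$.} Let $\nu_1\ge\dots\ge\nu_p$ be the frequencies of the factors, with $\nu_1>L\lambda$. The output at frequency $\lambda$ vanishes unless $\nu_2\ge\nu_1/(2p)\ge5\lambda$. We apply \eqref{bi} to $v_{\nu_2}v$, and \eqref{multi2} at frequency $\nu_1$ to the other $p-1$ factors. The total $L^1$ norm is bounded by
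\[
\lambda^{j+1}\sum_{\nu_1>L\lambda}\nu_1^{-\frac\alpha2}c_{\nu_1}c\cdot\nu_1^{\alpha-1-2\delta}c_{\nu_1}\lesssim\lambda^{j-2\delta}c^2,
\]
where we used $c_{\nu_1}^2\lesssim\nu_1^{-\alpha/2}c$.

{\bf B. The terms $\ell^az^b$ with $a+b=p$.} We may assume that $b\ge1$, since $P(\ell^p)=0$. Let $V=\ell^a$. By \eqref{comm} and Lemma~\ref{l:red},
\[
\lambda^{-j}A^j(u,\partial_x(Vz^b))=\partial_x(VF)+VG-V_xF+O([vV_xz^b]),\qquad|F|\lesssim[z^{b+1}]_*.
\]
The term $VF$ goes into the flux $r^j$, in agreement with \eqref{f}.

The term $VG$ is present only for $b\ge2$. Then $[\ell^az^{b-1}]$ has $p-1$ factors, one of them at frequency $\approx\lambda$. By \eqref{G} and \eqref{multi2},
\[
\|VG\|_1\lesssim\lambda^{1-\frac\alpha2}c^2\cdot\lambda^{\alpha-1-2\delta}c\lesssim\lambda^{-2\delta}c^2.
\]

The last two terms are present only for $a\ge1$. They are bounded by brackets $[v_\nu\,\ell_x\cdot\ell^{a-1}z^b]$ with $d(\nu,\lambda)\le3\kappa$. We use \eqref{bi-sum} for the first two factors and \eqref{multi2} for the rest. This gives the $L^1$ bound $\lambda^{1-\alpha}c\cdot\lambda^{\alpha-1-2\delta}c=\lambda^{-2\delta}c^2$.

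Thus all the sources are negligible, and Proposition~\ref{p:df} is proved for $p\ge4$.

\subsection{The case \texorpdfstring{$p=3$}{p=3}}
Now $\theta_0=\alpha$, so \eqref{G} and \eqref{lin} read
\begin{equation}\label{cubic-bds}
\|VG\|_1\lesssim\lambda c^2\|V[g^{n-2}]\|_2,\qquad\|v_\nu\|_8^4\lesssim\lambda c^4,\qquad\|v_\nu\|_6^6\lesssim\lambda^{\frac43}c^6,\qquad\nu\approx\lambda.
\end{equation}
We split $u^3$ in \eqref{df0} into three groups of terms, treated in A, B and C below.

{\bf A. Terms with at least two factors from $\ell$.} By frequency localization only $3Vz_0$ contributes, where $V=\ell^2$ and $z_0=\sum_{\lambda/2\le\nu\le2\lambda}u_\nu$. Since $Pz_0=v$, we have $2A^j(u,\partial_xz_0)=\partial_x\rho^j$. Hence \eqref{comm} gives
\[
2A^j(u,\partial_x(Vz_0))=\partial_x(V\rho^j)+O(\lambda^j[v\,\ell_x\cdot\ell z_0]).
\]
The flux $V\rho^j$ agrees with \eqref{f}. By \eqref{bi-sum} the error has $L^1$ norm $O(\lambda^{j+1-\frac32\alpha}c^2\log\lambda)$, so it is negligible.

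{\bf B. The other terms with a factor outside $z$.} Let $\nu_1\ge\nu_2\ge\nu_3\ge\nu_4$ be the three frequencies together with $\lambda$. Then
\[
\nu_1\ge\lambda,\qquad\nu_3\ge\lambda/30,\qquad\nu_4\le\nu_1/30.
\]
The term vanishes unless there are $\xi_k$ with $e^{-\kappa}\nu_k\le|\xi_k|\le e^\kappa\nu_k$ and $\sum\xi_k=0$. This forces $\nu_2\ge\nu_1/4$. It also forces $\nu_3\le\frac34\nu_1$, since otherwise $|\xi_1+\xi_2+\xi_3|\ge\frac25\nu_1>|\xi_4|$.

Thus the pairs $(\nu_1,\nu_3)$ and $(\nu_2,\nu_4)$ obey bilinear bounds without loss. We use \eqref{bi} for the first pair, noting that $\sum_{\nu_3}c_{\nu_3}\lesssim\lambda^{-\alpha/2}$, and \eqref{bi-sum} for the second. The total $L^1$ norm is bounded by
\[
\lambda^{j+1}\sum_{\nu_1\ge\lambda}\nu_1^{-\alpha}c_{\nu_1}^2\lambda^{-\frac\alpha2}\log(2\nu_1)\lesssim\lambda^{j+1-\frac32\alpha}c^2\log\lambda,
\]
which is negligible.

{\bf C. The term $z^3$.} This is where the density is corrected. Write the symmetrized symbol of $-2A^j(z,\partial_xz^3)$ as $i\lambda^{j+1}m(\xi/\lambda)$, and let $\Omega=\sum_{k=1}^4\omega(\xi_k)$. Lemma~\ref{l:div}(b) gives
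\[
m+\Omega b=\zeta r,
\]
with $b$ real, symmetric and even. Since $m$ is supported in $\Sigma$, we may replace $b$ and $r$ by $\psi b$ and $\psi r$, with $\psi$ as in \eqref{psi}. We then multiply both by a symmetric even cutoff which is compactly supported in $(\R\setminus\{0\})^4$ and equals $1$ on the rescaled spectrum of $z^{\otimes4}$.

Let $\mathcal B$ be the quartic multiplier with symbol $\lambda^{j-\alpha}b(\xi/\lambda)$, and set
\[
\beta^j=\mathcal B(z,z,z,z),\qquad|\beta^j|\lesssim\lambda^{j-\alpha}[z^4]_*.
\]
We have $z=\chi(D/\lambda)u$ with a fixed even $\chi\in C_c^\infty(\R\setminus\{0\})$. Differentiating $\beta^j$ in time, we obtain
\[
\partial_t\beta^j-2A^j(z,\partial_xz^3)=\partial_xF_4-4\mathcal B\big(z,z,z,\partial_x\chi(D/\lambda)u^3\big).
\]
Here $F_4$ has the symbol $\lambda^jr(\xi/\lambda)$, so $|F_4|\lesssim\lambda^j[z^4]_*$.

{\bf D. The sextic remainder.} It remains to treat the last term in the above identity. We expand $u^3$ once more, and let $\ell'=\sum_{\nu<\lambda/L^2}u_\nu$. The term $(\ell')^3$ gives no contribution.

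Suppose that the three frequencies $\nu_1\ge\nu_2\ge\nu_3$ satisfy $\nu_1>L^2\lambda$. Then $\nu_2\ge\nu_1/3$. We pair each of $v_{\nu_1}$ and $v_{\nu_2}$ with a factor $z$ and apply \eqref{bi}. The two remaining factors are bounded by \eqref{inf}. This gives the $L^1$ bound
\[
\lambda^{j+1-\alpha}\sum_{\nu_1>\lambda}\nu_1^{-\alpha}c_{\nu_1}^2c^2\,\nu_1^\gamma\lambda^\gamma\lesssim\lambda^{j+2-4\alpha}c^2.
\]
For the terms $(\ell')^2w$ and $\ell'w^2$ we use \eqref{bi-sum}, \eqref{inf} and \eqref{cubic-bds} to get the $L^1$ bounds
\begin{align*}
\lambda^{j+1-\alpha}\big(\lambda^{-\frac\alpha2}c\log\lambda\big)^2\lambda^{2\gamma}&=\lambda^{j+2-3\alpha}c^2\log^2\lambda,\\
\lambda^{j+1-\alpha}\big(\lambda^{-\frac\alpha2}c\log\lambda\big)\lambda c^4&\lesssim\lambda^{j+2-3\alpha}c^2\log\lambda.
\end{align*}
All three contributions are negligible.

Finally we consider $w^3$. Since $z=\chi(D/\lambda)w$, its contribution is a constant multiple of $\lambda^{j-\alpha}\mathcal M(w)$ with $n=6$. The symbol is the symmetrization of
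\[
b(\xi_1,\xi_2,\xi_3,\eta)\,\eta\,\chi(\eta)\chi(\xi_1)\chi(\xi_2)\chi(\xi_3),\qquad\eta=\xi_4+\xi_5+\xi_6.
\]
This is smooth and real, and it is odd because $b$ and $\chi$ are even. So Lemma~\ref{l:red} applies. It produces a flux bounded by $\lambda^{j-\alpha}[w^6]$, which is the last term in \eqref{f}. By \eqref{cubic-bds} the corresponding source has $L^1$ norm
\[
O(\lambda^{j-\alpha}\cdot\lambda c^2\cdot\lambda c^4)=O(\lambda^{j+2-3\alpha}c^2),
\]
so it is negligible. This completes the proof of Proposition~\ref{p:df}.

\section{Interaction Morawetz estimates}\label{s:mor}

Here we prove Proposition~\ref{p:main}. By \eqref{f-small},
\begin{equation}\label{beta}
\|\beta^j\|_{L^\infty L^1}\lesssim N^{-\delta}\lambda^jc_\lambda^2.
\end{equation}
Integrating \eqref{df} with $j=0$, we get $\|v_\lambda(t)\|_{L^2}^2\le(C_0^2+O(N^{-\delta}))c_\lambda^2$. For large $N$ this gives \eqref{main-e}.

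If $1\le\lambda\le N$, then Bernstein's inequality yields $B(\lambda,\mu)\lesssim T^{\frac12}N^{\frac32}c_\lambda c_\mu\le N^{-\frac12}c_\lambda c_\mu$. For large $N$ this gives \eqref{main-b}. It remains to prove \eqref{main-b} for $\lambda>N$.

\subsection{The interaction functional}
Fix $\lambda>N$, $\mu\le\lambda$ and $h\in\R$, and let $\theta=\theta(\lambda,\mu)$. Quantities without a tilde refer to the frequency $\lambda$. Those with a tilde refer to the frequency $\mu$ and are translated by $h$; for instance $\tv=v_\mu^h$. With $\varrho^j=\rho^j+\beta^j$ and $\Phi^j=\phi^j+r^j$ we define
\[
I(t)=\iint_{x>y}\varrho^0(x)\tilde\varrho^1(y)-\varrho^1(x)\tilde\varrho^0(y)\,dxdy.
\]
By \eqref{boot} and \eqref{beta}, for large $N$ we have
\begin{equation}\label{I}
|I(t)|\le C_1\lambda c_\lambda^2c_\mu^2,
\end{equation}
where $C_1$ depends only on $C_0$. The identities \eqref{df} and the bound \eqref{source} give
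\begin{equation}\label{dI}
I(T)-I(0)=\int_0^T\!\!\int\varrho^0\tilde\Phi^1-\Phi^0\tilde\varrho^1-\varrho^1\tilde\Phi^0+\Phi^1\tilde\varrho^0\,dxdt+O(N^{-\delta}\lambda c_\lambda^2c_\mu^2).
\end{equation}
The leading part of the integral is
\[
J_h=\int_0^T\!\!\int\rho^0\tilde\phi^1-\phi^0\tilde\rho^1-\rho^1\tilde\phi^0+\phi^1\tilde\rho^0\,dxdt.
\]
By Proposition~\ref{p:df}(ii) the rest of the integral is $O(\lambda\,\mathrm{err})$, where
\[
\mathrm{err}=\lambda^\alpha\big\|f[\tv^2]+[v^2]\tilde f+f\tilde f\big\|_1,\qquad f=f_\lambda,\quad\tilde f=f_\mu^h.
\]

\subsection{The leading term}

\begin{lemma}\label{l:pos}
If $\kappa$ is small enough, depending only on $\alpha$, then
\[
\sup_hJ_h\ge\tfrac12\lambda^{\alpha-1}B(\lambda,\mu)^2.
\]
\end{lemma}

\begin{proof}
Let $\xi,\eta$ be the frequency variables for $v$ as in \eqref{symbols}, and $\xi',\eta'$ those for $\tv$. Integration in $x$ imposes the relation $\xi-\eta'=\eta-\xi'$. On this set the symbol of the integrand is
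\[
\big(q(\xi,\eta)-q(\xi',\eta')\big)\,\frac{\xi+\eta-\xi'-\eta'}2.
\]
We write $q(\xi,\eta)=\int_0^1\omega'(\tau\xi+(1-\tau)\eta)\,d\tau$ and $q(\xi',\eta')=\int_0^1\omega'(\tau\eta'+(1-\tau)\xi')\,d\tau$. The two arguments of $\omega'$ differ by $\xi-\eta'$ for every $\tau$. Hence the symbol equals $(\xi-\eta')(\eta-\xi')\,g$, where
\[
g=\int_0^1\Gamma\big(\tau\xi+(1-\tau)\eta,\ \tau\eta'+(1-\tau)\xi'\big)\,d\tau,\qquad\Gamma(x,y)=(1+\alpha)\frac{x^\alpha-y^\alpha}{x-y}.
\]

Let $g_0=\Gamma(\lambda,\mu)$. Since $\omega''$ is decreasing on $(0,\infty)$ and $\alpha(1+\alpha)>1$, we have $g_0\ge\omega''(\lambda)\ge\lambda^{\alpha-1}$. The contribution of $g_0$ to $J_h$ is exactly $g_0\|\partial_x(v\bar\tv)\|_2^2$.

For $x\approx\lambda$ and $y\approx\mu$ we have
\[
|(\lambda\partial_x)^a(\mu\partial_y)^b\Gamma|\le C_{a,b,\alpha}\lambda^{\alpha-1},
\]
uniformly in $\mu\le\lambda$. For $\mu\ll\lambda$ this is clear from the formula for $\Gamma$. For $\mu\approx\lambda$ it follows by writing $\Gamma$ as an average of $\omega''$.

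We pass to the variables $\frac{\xi-\lambda}{\kappa\lambda}$, $\frac{\eta-\lambda}{\kappa\lambda}$, $\frac{\xi'-\mu}{\kappa\mu}$, $\frac{\eta'-\mu}{\kappa\mu}$, in which the spectra lie in $[-2,2]^4$. On $[-4,4]^4$ the $C^5$ norm of $g-g_0$ is at most $C_\alpha\kappa\lambda^{\alpha-1}$. Thus, on the spectra, $g-g_0$ is a superposition of plane waves with total weight at most $C_2\kappa\lambda^{\alpha-1}$, where $C_2$ depends only on $\alpha$. Each plane wave translates the four factors, so by the Cauchy-Schwarz inequality it contributes at most $B(\lambda,\mu)^2$. We obtain
\[
J_h\ge\lambda^{\alpha-1}\big(\|\partial_x(v\bar\tv)\|_2^2-C_2\kappa B(\lambda,\mu)^2\big).
\]
We require $C_2\kappa\le\frac12$ and take the supremum over $h$.
\end{proof}

\subsection{The error terms}

\begin{lemma}\label{l:err}
Uniformly in $h$ we have $\mathrm{err}\lesssim N^{-\delta}\lambda^\theta c_\lambda^2c_\mu^2$.
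\end{lemma}

\begin{proof}
{\bf Case 1: $\mu\le\lambda/(2L^4)$.} By \eqref{f-small},
\[
\mathrm{err}\lesssim N^{-\delta}\lambda^\alpha\big\|[w^2][\tilde w^2]\big\|_1.
\]
Each frequency in $\tilde w$ is at most half of each frequency in $w$. Two applications of \eqref{bi}, without loss, give the result.

In the remaining cases $\mu\approx\lambda$, and we write $c=c_\lambda\approx c_\mu$.

{\bf Case 2: $\mu\approx\lambda$ and $p\ge4$.} In the term $f\tilde f$ we bound $\tilde f$ by \eqref{f-small}. After this, by \eqref{f}, each term in $\mathrm{err}$ has four factors at frequency $\approx\lambda$ and $p-1$ factors at frequency $\lesssim\lambda$. So \eqref{multi1} applies.

{\bf Case 3: $\mu\approx\lambda$ and $p=3$.} Write $f=f'+f''$ with $f'=\lambda^{-\alpha}[\ell^2v^2]$. By \eqref{inf} we have $f'\lesssim[v^2]$ and $f''\lesssim\lambda^{-\alpha}[w^4]$. The same holds for $\tilde f$, so
\[
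f\tilde f\lesssim[v^2]\tilde f+f[\tv^2]+\lambda^{-2\alpha}[w^4\tilde w^4].
\]
Up to interchanging the roles of $\lambda$ and $\mu$, we are left with three types of terms in $\mathrm{err}$,
\[
e_1=\big\|[z^4]_*[\tv^2]\big\|_1,\qquad e_2=\big\|[\ell^2v^2\tv^2]\big\|_1,\qquad e_3=\lambda^{-\alpha}\big\|[v_{\nu_1}\cdots v_{\nu_8}]\big\|_1,\quad\nu_k\approx\lambda.
\]
The last one is bounded by \eqref{cubic-bds},
\[
e_3\lesssim\lambda^{2-\alpha}c^8\lesssim\lambda^{2-3\alpha}c^4.
\]
For the other two we distinguish two subcases.

(a) $d(\lambda,\mu)\ge6\kappa$. Each term in $[z^4]_*$ contains a factor $v_\nu$ with $d(\nu,\mu)\ge d(\lambda,\mu)-3\kappa\ge3\kappa$. The loss exponent for the pair $\nu,\mu$ is at most $\theta+12\kappa$. We apply \eqref{bi} to this pair and place the other four factors in $L^8$. This gives
\[
e_1\lesssim\lambda^{-\frac\alpha2+\frac\theta2+6\kappa}c^2\cdot\lambda c^4\lesssim\lambda^{1-\frac32\alpha+6\kappa}\lambda^\theta c^4.
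\]
For $e_2$ we use \eqref{inf} for $\ell$ and apply \eqref{bi} twice, to get $e_2\lesssim\lambda^{1-2\alpha}\lambda^\theta c^4$.

(b) $d(\lambda,\mu)<6\kappa$. Now almost the full loss is available, since $\theta\ge\alpha-24\kappa$. By the $L^6$ bound in \eqref{cubic-bds},
\[
e_1\lesssim\lambda^{\frac43}c^6\lesssim\lambda^{\frac43-2\alpha+24\kappa}\lambda^\theta c^4.
\]
For $e_2$ we apply \eqref{bi-sum} twice to $\ell v$ and use $\|\tv\|_\infty^2\lesssim\lambda c^2$. This gives
\[
e_2\lesssim\lambda^{1-\alpha}c^4\log^2\lambda\lesssim\lambda^{1-2\alpha+24\kappa}\lambda^\theta c^4\log^2\lambda.
\]
By \eqref{delta} and $\kappa\le\delta/100$, each of these bounds is $O(\lambda^{-\delta}\lambda^\theta c^4)$.
\end{proof}

Combining \eqref{I}, \eqref{dI} and the two lemmas, we arrive at
\[
\tfrac12\lambda^{\alpha-1}B(\lambda,\mu)^2\le\big(2C_1+O(N^{-\delta})\big)\lambda^{1+\theta}c_\lambda^2c_\mu^2.
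\]
We set $K=(6C_1)^{1/2}$, which does not depend on $R$ or $N$. We then choose $N$ so large that the $O(N^{-\delta})$ term is at most $C_1$. This gives \eqref{main-b} and completes the proof of Proposition~\ref{p:main}.

\section{Lifespan bounds and global solutions}\label{s:end}

\subsection{Proof of Theorem~\ref{t:life}}
Let $T=N^{-s-4}$, and suppose first that $u_0\in H^\infty$. We use \eqref{main-e} and \eqref{env} at frequencies $\lambda\ge1$, and the conservation of mass at low frequencies. This gives the bound in \eqref{Hs} for all $t\le T$ with $t<T^*$. The local theory then shows that $T^*>T$.

For $u_0\in H^s$ we apply this to the frequency truncations of $u_0$, whose norms are no larger than those of $u_0$. By continuous dependence the bound passes to $u$ on each compact subinterval of $[0,T]\cap[0,T^*)$. Again it follows that $T^*>T$.

Now suppose that $T^*<\infty$. If $\|u(t_n)\|_{H^{\alpha/2}}$ were bounded along a sequence $t_n\to T^*$, we could restart from $t_n$ and go past $T^*$. Hence $\|u(t)\|_{H^{\alpha/2}}\to\infty$. By the conservation laws $\int u^{p+1}dx\to\infty$. Since this integral is at most $\|u\|_{L^\infty}^{p-1}M(u_0)$, we also get $\|u(t)\|_{L^\infty}\to\infty$.

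\subsection{Proof of Theorem~\ref{t:global}}
The bound in the energy space follows from a well known variational argument, see \cite{HR,FLP}, which we recall. Let $q=\frac{p-1}{2\alpha}>1$. By \cite{W,FL}, the ground state gives equality in the sharp Gagliardo-Nirenberg inequality
\[
\int|f|^{p+1}dx\le C_Q\||D|^{\frac\alpha2}f\|_{L^2}^{2q}\|f\|_{L^2}^{p+1-2q},
\]
and it satisfies the Pohozaev identity $(p+1)\||D|^{\frac\alpha2}Q\|_{L^2}^2=2q\int Q^{p+1}dx$.

Set $Y(f)=M(f)^{k_*}\||D|^{\frac\alpha2}f\|_{L^2}^2$. By the choice of $k_*$,
\[
M(f)^{k_*}E(f)\ge\Psi(Y(f)),\qquad\Psi(Y)=\frac Y2-\frac{C_Q}{p+1}Y^q,
\]
with equality for $f=Q$. The Pohozaev identity says that $Y(Q)$ is the maximum point of $\Psi$. The first condition in \eqref{below} and the conservation laws give $\Psi(Y(u(t)))<\Psi(Y(Q))$, so $Y(u(t))\ne Y(Q)$. By the second condition and continuity, $Y(u(t))<Y(Q)$ for all $t<T^*$.

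Thus $u$ is bounded in $H^{\alpha/2}$, and Theorem~\ref{t:life} can be iterated with a fixed time step. This gives $T^*=\infty$ and the exponential bound in $H^s$. Negative times follow from the symmetry $(t,x)\to(-t,-x)$.

\appendix

\section{Division of symmetric odd symbols}\label{s:div}

Let $U_n=(\R\setminus\{0\})^n$, $\zeta=\xi_1+\dots+\xi_n$ and $\Omega=\omega(\xi_1)+\dots+\omega(\xi_n)$. Part (b) below is a version for real solutions of the division used in \cite{IT1,IT4}.

\begin{lemma}\label{l:div}
Let $n\ge2$, and let $m\in C^\infty(U_n)$ be real and symmetric, with $m(-\xi)=-m(\xi)$.

a) There are $m_0,m_{kl}\in C^\infty(U_n)$, with $m_{kl}=0$ where $\xi_k\xi_l>0$, such that
\[
m=\zeta m_0+\sum_{k<l}(\xi_k+\xi_l)m_{kl}.
\]
If $n=2$ we can take $m_{12}=0$.

b) If $n=4$, there are real $b,r\in C^\infty(U_4)$, with $b$ symmetric and even, such that $m+\Omega b=\zeta r$.
\end{lemma}

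\begin{proof}
In both parts we use that $m(\xi)=0$ whenever $-\xi$ is a permutation of $\xi$.

a) We work separately in each open orthant $O$. Let $\mathcal L$ be the set of linear forms consisting of $\zeta$ and of those $\xi_k+\xi_l$ for which $\xi_k$ and $\xi_l$ have opposite signs in $O$. If these forms have no common zero in $O$, we write
\[
m=\sum_{e\in\mathcal L}e\cdot\frac{e\,m}{\sum_{e'\in\mathcal L}(e')^2}.
\]

Otherwise both signs occur in $O$, and at a common zero all the $|\xi_k|$ are equal. Since $\zeta=0$ there, the two signs occur equally often. The common zero set of $\mathcal L$ is then a line $Z$, and $m=0$ on $Z\cap O$. The orthogonal projection $\Pi$ onto $Z$ replaces each $|\xi_k|$ by their average, so it maps $O$ into $O$. As $O$ is convex,
\[
m(\xi)=(\xi-\Pi\xi)\cdot\int_0^1\nabla m\big(\Pi\xi+\tau(\xi-\Pi\xi)\big)\,d\tau.
\]
The components of $\xi-\Pi\xi$ vanish on $Z$, so they are linear combinations of the forms in $\mathcal L$. This gives the decomposition. For $n=2$ the only form in $\mathcal L$ is $\zeta$.

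b) We claim that $m/\Omega$ extends to a smooth function on $H=U_4\cap\{\zeta=0\}$. If three of the $\xi_k$ have the same sign, then $\Omega\ne0$, because $\omega$ is odd and strictly superadditive on $(0,\infty)$.

Otherwise we may assume that $\xi_1,\xi_2>0>\xi_3,\xi_4$. On $H$ we use the coordinates $\xi_1$, $x=-\xi_1-\xi_3$ and $y=-\xi_1-\xi_4$. Then
\begin{align*}
\Omega&=\omega(\xi_1)+\omega(\xi_1+x+y)-\omega(\xi_1+x)-\omega(\xi_1+y)\\
&=xy\int_0^1\!\!\int_0^1\omega''(\xi_1+\tau x+\tau'y)\,d\tau d\tau'.
\end{align*}
The argument of $\omega''$ lies in the convex hull of the $|\xi_k|$, so the double integral is smooth and positive. On each of the planes $x=0$ and $y=0$, the point $-\xi$ is a permutation of $\xi$. Thus $m$ vanishes on both, and is smoothly divisible by $xy$. This proves the claim.

The function $-m/\Omega$ is symmetric and even on $H$, and $H$ is a closed submanifold of $U_4$. We extend it smoothly to $U_4$, and define $b$ by averaging the extension over permutations and over $\xi\to-\xi$. Then $m+\Omega b$ vanishes on $H$, so $r=(m+\Omega b)/\zeta$ is smooth in $U_4$.
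\end{proof}

\end{document}
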